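\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[title]{appendix}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
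\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Validity of the Viscous and Thermal Boundary Layer Expansion for the Compressible Navier--Stokes--Fourier Equations with Analytic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the vanishing viscosity and heat conductivity limit for the unsteady compressible Navier--Stokes--Fourier equations with the no-slip condition, in any dimension $d\ge2$. The data are analytic, independent of the viscosity, and satisfy finitely many compatibility conditions. The solution exists on a time interval independent of the viscosity. In $L^\infty$, it differs from the sum of the Euler flow and the compressible boundary layer by the order of the layer thickness. No smallness, monotonicity, symmetry or Mach number condition is imposed. The proof straightens the front of the sound radiated by the layer and propagates analyticity along the scaling vector field tangent to this front.
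\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the limit $\e\to0$ in the following initial-boundary value problem for a viscous, heat conducting ideal gas in $\{t>0,\ x\in\T^{d-1},\ y>0\}$, $d\ge2$:
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho\bu)=0,\\
&\rho(\p_t+\bu\cdot\nabla)\bu+\nabla p=\e^2\dv\mathbb S,\\
&\tfrac1{\gamma-1}\rho(\p_t+\bu\cdot\nabla)\theta+p\dv\bu=\e^2\big(\dv(\kappa\nabla\theta)+\mathbb S:\nabla\bu\big),\\
&u=u_w,\quad v=0,\quad\text{and either }\p_y\theta=0\text{ or }\theta=\theta_w\quad\text{on }y=0,\\
&(\rho,\bu,\theta)|_{t=0}=(\rho_0,\bu_0,\theta_0).
\end{aligned}\right.
\end{equation}
Here $\bu=(u,v)\in\R^{d-1}\times\R$, $p=\rho\theta$, $\gamma>1$ and $\mathbb S=\mu(\nabla\bu+\nabla\bu^{T})+\mu'(\dv\bu)\mathrm{Id}$. The coefficients $\mu,\mu',\kappa$ are real analytic functions of $\theta>0$, with $\mu$, $2\mu+\mu'$ and $\kappa$ positive. The wall velocity $u_w$ and the wall temperature $\theta_w>0$ are real analytic functions of $(t,x)$; a wall at rest has $u_w=0$. None of the data depends on $\e$.

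Away from the wall the limit should be the solution $(\rho^E,\bu^E,\theta^E)$ of the Euler equations with the same initial data and $v^E|_{y=0}=0$. At distance $y=\e\eta$ one expects $(\rho,u,v/\e,\theta)$ to approach a solution $(\rho^P,u^P,v^P,\theta^P)$ of the compressible boundary layer equations
\begin{equation}\label{BL}
\left\{\begin{aligned}
&\p_t\rho+\dv_x(\rho u)+\p_\eta(\rho v)=0,\qquad \rho\theta=\bar p^E,\\
&\rho(\p_t+u\cdot\nabla_x+v\p_\eta)u+\nabla_x\bar p^E=\p_\eta(\mu\p_\eta u),\\
&\tfrac1{\gamma-1}\rho(\p_t+u\cdot\nabla_x+v\p_\eta)\theta+\bar p^E(\dv_xu+\p_\eta v)=\p_\eta(\kappa\p_\eta\theta)+\mu|\p_\eta u|^2,\\
&u=u_w,\quad v=0,\quad\text{and either }\p_\eta\theta=0\text{ or }\theta=\theta_w\quad\text{on }\eta=0,\\
&\lim_{\eta\to\infty}(u,\theta)=(\bar u^E,\bar\theta^E),\qquad(u,\theta)|_{t=0}=(\bar u_0,\bar\theta_0),
\end{aligned}\right.
\end{equation}
where a bar denotes the trace on the wall.

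For incompressible fluids, Prandtl's expansion \cite{Pr} was justified for analytic data by Sammartino and Caflisch \cite{SC}. Later work treats data analytic only near the wall \cite{Ma,KVW} and Gevrey perturbations of stable shear layers \cite{GMM}. Strong regularity assumptions are to be expected, since both the layer equation \cite{GD} and the expansion \cite{Gr} are unstable in Sobolev spaces.

Much less is known for a gas. The equations of the coupled viscous and thermal layers were derived by Liu, Wang and Yang \cite{LWY}, who solved them for monotone data. For a constant outer flow, Wang and Zhao \cite{WZ} solved them in the Gevrey class 2, as had been done for the Prandtl equation in \cite{DG}. These results leave open whether the layer equations describe the solutions of \eqref{NSF}. The limit has been justified for linearized equations \cite{XY,DJ}, for circularly symmetric flows \cite{LW}, and under slip conditions, where the layer is weak \cite{WW,Wa}. A Kato-type criterion is given in \cite{Su}. The two results closest to ours are the following. Guo and Wang \cite{GW} treat \emph{steady} two-dimensional subsonic flows near an outer shear flow. Wang, Wang and Zhang \cite{WWZ} treat unsteady two-dimensional \emph{isentropic} flows with analytic compatible data; there is then no thermal layer, and the density is constant across the viscous layer to leading order. To our knowledge, neither the expansion nor the convergence to the Euler flow was known for unsteady solutions of \eqref{NSF} without symmetry.

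We prove both. For $0<r<1/2$ let
\[
\mathcal D_r=\{(x,y)\text{ complex}:\ |\mathrm{Im}\,x|<r,\ \mathrm{dist}(y,\R_+)<r(1+|y|)\}.
\]

\begin{theorem}\label{thm:main}
There is an integer $M$, independent of the data, with the following property. Assume that
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $(\log\rho_0,\bu_0,\log\theta_0)$ extends holomorphically to some $\mathcal D_{r_0}$, where it differs from a constant vector by $O((1+|y|)^{-1})$;
\item for all $0<\e\le1$ the compatibility conditions of \eqref{NSF} hold up to order $M$. That is, the Taylor polynomial of degree $M$ in $t$, computed from the equations and the data, satisfies the boundary conditions up to $O(t^{M+1})$.
\end{enumerate}
Then there are $T,C,\e_0>0$ such that the Euler equations and \eqref{BL} have classical solutions on $[0,T]$, and for $0<\e<\e_0$ the problem \eqref{NSF} has a strong solution on $[0,T]$. With $f^b=f^P-\bar f^E$, this solution satisfies
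\begin{equation}\label{main}
\Big|(\rho^\e,u^\e,\theta^\e)-(\rho^E,u^E,\theta^E)-(\rho^b,u^b,\theta^b)\Big(t,x,\frac y\e\Big)\Big|+|v^\e-v^E|+|p^\e-p^E|\le C\e
\end{equation}
on $[0,T]\times\T^{d-1}\times\R_+$. In particular it converges to the Euler solution in $L^\infty(0,T;L^2_{\rm loc})$, up to the wall, at the rate $\e^{1/2}$.
\end{theorem}

By a strong solution we mean that $\log\rho,\bu,\log\theta,\nabla\bu,\nabla\theta$ are bounded and that the other derivatives in \eqref{NSF} lie in $L^\infty+L^{d+3}$. Such a solution is unique, by the usual $L^2$ estimate for the difference with the weight $e^{-y}$.

\begin{remark}
Consider an insulated wall at rest. Then (H2) holds for all data that equal a constant state at rest up to $O(y^{n})$, $n=2M+2$, because each time derivative lowers the order of vanishing by at most two. The layers are nevertheless of size one as $\e\to0$. For instance, take $\bu_0=0$, $\theta_0=\rho_0^{\gamma-1}$ and $\log\rho_0=y^n(1+y^2)^{-1-n/2}\cos x_1$. The Euler solution is analytic by reflection, and its Taylor series gives
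\[
\bar u_1^E=\frac{\gamma^{1+n/2}}{n+1}\,t^{n+1}\sin x_1+O(t^{n+2}).
\]
Hence $u^b\not\equiv0$. Also $\theta^b\not\equiv0$, since otherwise the entropy would be constant in the layer and the third line of \eqref{BL} would give $\p_\eta u^P=0$.

For a constant outer flow and constant coefficients, the equations in \eqref{BL} are, up to normalization, those of \cite{WZ}. In our setting their solution is generated by a moving or heated wall. We do not treat layers already present at $t=0$, and we do not optimize $M$. Also, (H1) asks for analyticity in a larger domain than \cite{WWZ} does.
\end{remark}

\begin{remark}
As in the incompressible case, the product of the error in $v$ with $\p_yu^b\sim\e^{-1}$ costs one derivative, which forces analyticity in $x$. Two further difficulties arise for \eqref{NSF}.
\begin{enumerate}[label=(\Roman*)]
\item The layer radiates sound, which is not analytic in time at $t=0$. If the sound speed depends on $x$, this singularity travels on a curved front, across which analyticity in $x$ is lost. Moreover, the sound speed changes by $O(1)$ across the thermal layer.
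\item The density has a strong layer but no diffusion, and $\p_yv$ is not a tangential derivative of the other unknowns.
\end{enumerate}
\end{remark}

To deal with (I), we choose a normal coordinate $z$ in which the front is $\{z=t\}$, and we propagate analyticity with respect to $\p_x$ and
\[
S=t\p_t+z\p_z .
\]
These fields are tangent to the front, to the wall and to $\{t=0\}$. Hence they require no further compatibility conditions. Two algebraic identities, \eqref{id1} and \eqref{id2}, show that modulo $S$ the transport in $z$ disappears and the sound speed equals one. The field $S$ also controls $tv/y$, which resolves (II). The linearized equations thus become a small perturbation of a one-dimensional system in which $x$ is a parameter. Tangential viscosity fits into this scheme for frequencies up to $\e^{-2}$, so we first solve \eqref{NSF} up to an error $e^{-c/\e^2}$. A crude stability estimate, with growth $e^{Ct/\e^2}$, then removes this error.

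Several ingredients are known. The use of the continuity equation and Hardy's operator to handle $v/y$ comes from \cite{WWZ}. Our norms with decreasing radius are close to those of \cite{DG}. Correcting an approximate solution of high order follows \cite{GG}. Analytic hyperbolic problems with fronts issuing from a common edge were solved in \cite{Ha}. The estimate of the density gradient in the appendix is the classical one of \cite{MN}.

Section 2 introduces the coordinates and the function spaces. Section 3 constructs approximate solutions, and Section 4 estimates the remainder. Theorem \ref{thm:main} is proved in Section 5.

Throughout, $\nu=\e^2$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\e$ and of the parameters $r,K,T,\Lambda$ introduced below.

\section{Preliminaries}

\subsection{Coordinates adapted to the sound front}

Put $q=\log\rho$, $h=\log\theta$ and $\pi=q+h$. Let $\cA$ be the class of functions that are holomorphic and bounded, uniformly in $\e$, on $\{|t|<r\}\times\mathcal D_r$ for some $r>0$.

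We apply the Cauchy--Kowalewski theorem to the Euler equations on polydiscs of a fixed radius, ignoring the wall. This gives a solution $(q^\circ,\bu^\circ,h^\circ)\in\cA$ with the given initial data. It has the decay stated in (H1), because it depends holomorphically on the data. The time derivatives at $t=0$ computed from \eqref{NSF} are polynomials in $\e^2$, so (H2) also holds for $\e=0$. Thus $(q^\circ,\bu^\circ,h^\circ)$ satisfies the boundary conditions of \eqref{NSF} up to $O(t^{M+1})$.

Its two sound fronts $y=y_\pm(t,x)$ issuing from $\{t=y=0\}$ are the analytic solutions of
\[
\p_ty_\pm+u^\circ\cdot\nabla_xy_\pm=v^\circ\pm\sqrt{\gamma\theta^\circ(1+|\nabla_xy_\pm|^2)}\quad\text{at }y=y_\pm,\qquad y_\pm|_{t=0}=0 .
\]
We have $y_\pm=\pm(\gamma\bar\theta_0)^{1/2}t+O(t^2)$. Let $\psi(z)=k_0^{-1}\tanh(k_0z)$ and
\[
y=\Phi(t,x,z)=z+(\phi_1-1)\psi(z)+\phi_2\psi(z)^2,
\]
where the analytic functions $\phi_1,\phi_2$ of $(t,x)$ are determined by $\Phi(t,x,\pm t)=y_\pm$. Their values at $t=0$ do not depend on $k_0$, and $\phi_1|_{t=0}=(\gamma\bar\theta_0)^{1/2}$. Since $\Phi_z\ge\min(1,\phi_1)-2|\phi_2|/k_0$, we can fix $k_0$ so that $z\mapsto y$ is a diffeomorphism of $\R_+$ for small $t$. Then $\Phi-z$ and $1/\Phi_z$ belong to $\cA$.

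We replace $\bu$ by
\[
U=u+v\nabla_x\Phi,\qquad V=(\p_t+\bu\cdot\nabla)z=\frac{v-\Phi_t-u\cdot\nabla_x\Phi}{\Phi_z},
\]
and put $W=(q,U,V,h)$, $\bw=(U,V,h)$. In the variables $(t,x,z)$ the equations \eqref{NSF} become $\cN_\e(W)=0$, where
\begin{equation}\label{N}
\cN_\e(W)=W_t+VW_z+\se V_z+\se_V\,a\,\pi_z+\cT-\e^2\big(BW_{zz}+Q[\bw_z]+\mathcal R\big).
\end{equation}
Here $\se=(1,0,0,\gamma-1)$, $\se_V=(0,0,1,0)$, $a=|\nabla z|^2e^h$, and
\[
B=\diag(0,b_U,b_V,b_h)=|\nabla z|^2e^{-q}\diag\big(0,\ \mu,\ 2\mu+\mu',\ (\gamma-1)\kappa\big).
\]
The other terms have the following form:
\begin{itemize}
\item $\cT$ is affine in $\p_xW$, and $Q$ is a quadratic form in $\bw_z$;
\item $\mathcal R$ is linear in $(\p_x\bw_z,\p_x^2\bw)$, plus a polynomial in $(\p_x\bw,\bw_z)$ of degree at most two, and of degree at most one in $\bw_z$;
\item $Q$ and $\mathcal R$ vanish in the row $q$.
\end{itemize}
All coefficients are holomorphic functions of $W$ near $W^\circ$, with values in $\cA$.

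To check \eqref{N}, note that $\p_t+\bu\cdot\nabla$ becomes $\p_t+u\cdot\nabla_x+V\p_z$, and that $\dv\bu-V_z$ contains no $z$-derivative of the unknowns. The rows $U$ and $V$ are the scalar products of the momentum equation with the vectors $\p_{x_i}(x,\Phi)$ and with $\nabla z$, which is orthogonal to them. This splitting diagonalizes the coefficient of $\p_z^2$ and removes $\pi_z$ from the row $U$.

The boundary conditions are $U=u_w$, $V=0$, and $h_z=0$ or $h=\log\theta_w$. The equations of the fronts become
\begin{equation}\label{front}
\gamma a(W^\circ)=(1\mp V^\circ)^2\qquad\text{on }z=\pm t .
\end{equation}
From now on the letters $q,U,V,h,\pi,\bw$ also denote the components of a perturbation $w$.

\subsection{Functional spaces}

Let $Z=(S,\p_{x_1},\dots,\p_{x_{d-1}})$ and $Y=z/\e$. Note that $S=t\p_t+Y\p_Y$. The functions below may depend on $\e$. They are defined on a time interval $[0,T]$ independent of $\e$, and all bounds are uniform in $\e$.

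\begin{definition}\label{def:classes}
Given $m$, call $f$ \emph{flat} if $\p_t^if|_{t=0}=0$ for $i<m$. We define four classes by requiring that the following quantities be at most $C^{|\alpha|+1}\alpha!$, for all $\alpha$ and all $i+j\le m$:
\[
\begin{aligned}
\cB&:\ \|Z^\alpha\p_t^i\p_z^jf\|_{L^\infty}, &\qquad \cO&:\ \sup_x\|Z^\alpha\p_t^i\p_z^jf\|_{L^2_{t,z}},\quad f\text{ flat},\\
\cM&:\ \|Z^\alpha\p_t^i(\e\p_z)^jf\|_{L^\infty}, &\cI&:\ \sup_x\|\langle Y\rangle^mZ^\alpha\p_t^i\p_Y^jf\|_{L^2_{t,Y}},\quad f\text{ flat}.
\end{aligned}
\]
The elements of $\cO$ that vanish for $z\ge t$ form the class $\cO^\wedge$.
\end{definition}

Each membership statement below holds with an index $m$ that tends to infinity with $M$. The proof uses finitely many such statements, so all the indices it needs are available once $M$ is large. We may likewise decrease $T$ finitely many times.

With this convention, the Cauchy, Sobolev and Leibniz inequalities give
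\[
\cA,\cO\subset\cB\subset\cM,\qquad\cI\subset\cM,\qquad\cB\cO\subset\cO,\qquad\cM\cI\subset\cI,\qquad z\cI\subset\e\cI .
\]
The operators $\p_t,\p_x$ preserve all four classes, $\p_z$ preserves $\cB$ and $\cO$, and $\e\p_z$ preserves $\cM$ and $\cI$. The integral $\int_Y^\infty$ preserves $\cI$. A linear substitution in $(t,z)$ commutes with $S$. Hence Hardy's operator
\[
\sA f=\int_0^1f(t,x,sz)\,ds
\]
commutes with $Z$ and preserves $\cB$ and $\cM$. Since $f-\bar f=z\sA f_z$, we have $(f-\bar f)\cI\subset\e\cI$ for $f\in\cB$. In the same way $f-f|_{t=0}\in t\cM$ for $f\in\cM$, and $\cI\subset t\cI$.

Finally, $\cB$ and $\cM$ are stable under holomorphic functions of elements with small supremum. Indeed, $\sum r^{|\alpha|+i+j}\|Z^\alpha\p_t^i\p_z^jf\|_{L^\infty}/(\alpha!\,i!\,j!)$ is an algebra norm that tends to $\|f\|_{L^\infty}$ as $r\to0$, and similarly for $\cM$.

\medskip
We next define the norms. Let $0<r\le1$, $K\ge1/r$ and $T\le1/K$. For $\Lambda\ge1$ and a function $g$ of $(t,z)$, or of $(t,Y)$, put $\|g\|=\|e^{-\Lambda t}g\|_{L^2((0,T)\times\R_+)}$. If $g|_{t=0}=0$, then
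\begin{equation}\label{poinc}
\Lambda\|g\|\le\|g_t\|,\qquad\|g\|\le T\|g_t\| .
\end{equation}

\begin{definition}\label{def:norms}
For $m\ge6$ let
\begin{gather*}
\|g\|_H=\sum_{i+j\le m}\|\p_t^i\p_z^jg\|,\qquad
\|g\|_I=\sum_{2i+j\le2m}\|\langle Y\rangle^m\p_t^i\p_Y^jg\|,\\
\|g\|_{\cH}=\sum_{2i+j\le2}\|(\nu\p_t)^i(\nu\p_z)^jg\| .
\end{gather*}
The corresponding spaces consist of the functions whose norm stays finite after extension by zero to $t<0$. For a family of norms $G$ depending on $\Lambda$, we write $\Lambda^sG$ for the family $\Lambda^s\|\cdot\|_G$. We put $\Lambda_\alpha=K(|\alpha|+1)$ and
\[
[g]_G=\sum_\alpha\frac{r^{|\alpha|}}{\alpha!}\sup_x\|Z^\alpha g\|_{G,\,\Lambda=\Lambda_\alpha}.
\]
\end{definition}

Every family used in this paper satisfies
\begin{equation}\label{mono}
\|g\|_{G,\Lambda'}\le\frac{\Lambda'}{\Lambda}\|g\|_{G,\Lambda}\quad(\Lambda'\ge\Lambda),\qquad\|g\|_{G,\Lambda}\lesssim\|g\|_{G,\Lambda+K}\quad(\Lambda\ge K),
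\end{equation}
the second because $KT\le1$. Commuting $Z^\alpha$ with $\p_t$, $\p_z$ or a homogeneous function of $(t,z)$ replaces $S$ by $S+\text{const}$. By the binomial formula and \eqref{mono}, this changes $[\,\cdot\,]_G$ by a bounded factor. We use this fact without comment.

\subsection{Product and resolvent related estimates}

\begin{lemma}\label{lem:prod}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $[Zg]_G\lesssim(rK)^{-1}[g]_{\Lambda G}$.
\item Let $f\in\cB$ if $G=H$, and $f\in\cM$ for the other norms. For small $r$, we have $[fg]_G\lesssim[g]_G$ and $[tfg]_G\lesssim T[g]_G$.
\item We have $[g_1g_2]_G\lesssim[g_1]_G[g_2]_G$ for $G=H,I$, and
\[
[g_1g_2]_{\cH}\lesssim\nu^{-1}[g_1]_{\cH}[g_2]_{\cH},\qquad\Big[g_1\int_0^Yg_2\Big]_I\lesssim[g_1]_I[g_2]_I .
\]
\item If $g_1$ and $g_2$ vanish for $z\ge t$, then
\[
\Big[\frac{g_1g_2}{t\pm z}\Big]_H+\Big[g_1\sA\Big(\frac{g_2}{t\pm z}\Big)\Big]_H\lesssim[g_1]_H[g_2]_H .
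\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), shift the index $\alpha$ and use $\alpha_j\le\Lambda_\alpha/K$ and \eqref{mono}. For (ii), use the Leibniz formula, \eqref{mono} and $\Lambda_{\alpha'+\alpha''}/\Lambda_{\alpha''}\le2^{|\alpha'|}$. When $\p_t$ falls on the factor $t$, use \eqref{poinc}.

Since $\Lambda_{\alpha'}+\Lambda_{\alpha''}=\Lambda_{\alpha'+\alpha''}+K$, it suffices in (iii) and (iv) to bound the product with parameter $\Lambda+\Lambda'$ by the factors with parameters $\Lambda$ and $\Lambda'$. By \eqref{poinc} and the vanishing at $t=0$, the Sobolev embeddings hold with constants independent of $\Lambda$ and $T$. The embeddings $H^2\subset L^\infty$ and $H^1_tL^2_z\cap L^2_tH^2_z\subset L^\infty_tH^1_z$ give (iii). The factor $\nu^{-1}$ comes from rescaling $(t,z)$ by $\nu$.

For (iv), a derivative of order at most $m$ of $g_1(t,z)g_2(t,sz)/(t\pm sz)$, $0<s\le1$, is bounded by terms
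\[
|\p^{k_1}g_1|(t,z)\,|\p^{k_2}g_2|(t,sz)\,(t-sz)^{-1-k_3},\qquad k_1+k_2+k_3\le m,
\]
supported where $t-sz\ge t-z\ge0$. By the Hardy and Taylor inequalities from $z=t$, the norm $\|g_i\|_H$ controls $(t-z)^{-j}\p^kg_i$ in $L^2$ for $j+k\le m$, and in $L^\infty$ for $j+k\le m-2$. Give $k_3$ powers to the factor with more derivatives, taken in $L^2$, and one power to the other factor, taken in $L^\infty$. The resulting constant is $Cs^{-1/2}$. Now set $s=1$, or integrate in $s$.
\end{proof}

The next lemma turns estimates at fixed $x$ into analytic estimates.

\begin{lemma}\label{lem:transfer}
Let $L=\p_t+A\p_z-\nu\p_z(b\p_z\,\cdot)$, where $A$ is a constant matrix and $b(x,z)\in\cA$ is diagonal. Impose zero initial data and homogeneous Dirichlet or Neumann conditions. Suppose that, for all $x$ and $\Lambda\ge K$, the equation $Lw=F$ is uniquely solvable, with
\[
\|w\|_{G'}\lesssim\|F\|_G,\qquad\|\nu\p_z(f\p_zw)\|_G\lesssim|f|\,\|w\|_{G'} .
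\]
Here $f$ is any diagonal matrix vanishing in the entries where $b$ does, and $|f|$ bounds a fixed number of its derivatives. Then $[w]_{G'}\lesssim[F]_G$ for small $r$. The same holds with $(z,\nu)$ replaced by $(Y,1)$.
\end{lemma}

\begin{proof}
The function $w^\sigma=w(e^\sigma t,x+x',e^\sigma z)$ satisfies the same initial and boundary conditions, and
\[
Lw^\sigma=e^\sigma F^\sigma+\nu\p_z\big((e^{-\sigma}b^\sigma-b)\p_zw^\sigma\big).
\]
Its Taylor coefficients at $(\sigma,x')=0$ are $Z^\alpha w/\alpha!$. The factor $e^{-\sigma}b^\sigma-b$ vanishes at this point, so the equations for the coefficients are triangular. Difference quotients, with $\sigma<0$, show successively that $Z^\alpha w\in G'$. Estimate $Z^\alpha w$ with $\Lambda=\Lambda_\alpha$ and sum over $|\alpha|\le n$. As in Lemma \ref{lem:prod}(ii), the last term contributes $Cr$ times the left-hand side. Absorb it and let $n\to\infty$.
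\end{proof}

\section{Approximate solutions}

\subsection{The Euler equations}

\begin{proposition}\label{prop:E}
There is $W^E\in W^\circ+\cO^\wedge$ with $\cN_0(W^E)=0$ and $\bar V^E=0$. For every $R\in\cO$ there is $w\in\cO$ with $\cN_0'(W^E)w=R$ and $\bar V=0$.
\end{proposition}

We compare the linearized Euler operator with the constant coefficient operator
\[
L_0w=w_t+\se V_z+\gamma^{-1}\se_V\pi_z .
\]

\begin{lemma}\label{lem:red}
Let $\underline W\in W^\circ+\cO^\wedge$ with $\underline V|_{z=0}=0$. Put
\[
\omega=1-\frac{t\underline V}z,\qquad\Gamma=\frac{\gamma a(\underline W)}{\omega^2},\qquad\beta=\frac{\Gamma-1}{t^2-z^2},\qquad Jw=(q,U,\omega V,h).
\]
Then $\omega^{\pm1},\beta,z\beta\in\cB$. Moreover, there is a diagonal matrix $D$ with $D^{\pm1}\in\cB$ such that
\[
D\cN_0'(\underline W)Jw=L_0w-\cK_0w,
\]
where $\cK_0w$ is a sum of terms $fw$, $fZw$ and $tf(\pi_t+\gamma V_z)$ with $f\in\cB$.
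\end{lemma}

\begin{proof}
We have $\underline V/z=\sA\underline V_z\in\cB$, so $\omega^{\pm1}\in\cB$ for small $T$. Extend $g=\underline W-W^\circ$ to $z<0$ by the usual $C^m$ reflection $g(z)=\sum_{j=1}^{m+1}c_jg(-jz)$. This preserves the bounds of Definition \ref{def:classes}, and the extension vanishes for $|z|\ge t$. By \eqref{front}, $\Gamma=1$ on $z=\pm t$. Hence $(\Gamma-1)/(z-t)$ and $-\beta$ are divided differences of $\Gamma$. They are averages of $\Gamma_z$ and $\Gamma_{zz}$ over linear substitutions in $(t,z)$. Therefore $(t+z)\beta$ and $\beta$ belong to $\cB$.

The first identity is
\begin{equation}\label{id1}
\p_t+\underline V\p_z=\omega\p_t+\frac{\underline V}zS .
\end{equation}
Divide the rows $q,U,h$ of $\cN_0'(\underline W)Jw$ by $\omega$, and the row $V$ by $\omega^2$. Up to terms $fw$ and $fZw$ we obtain $L_0w$, except that the row $V$ is $V_t+\gamma^{-1}\Gamma\pi_z$. The second identity, checked by expanding $S$, is
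\begin{equation}\label{id2}
V_t+\frac\Gamma\gamma\pi_z=(1+t^2\beta)\Big(V_t+\frac{\pi_z}\gamma\Big)-\frac\beta\gamma\big(zS\pi+\gamma tSV\big)+\frac{tz\beta}\gamma(\pi_t+\gamma V_z).
\end{equation}
It remains to divide this row by $1+t^2\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:E}]
(1) \underline{The linear problem}. In terms of $w_\pm=\pi\pm\gamma V$ and $w_0=(U,h-(\gamma-1)q)$, the problem $L_0w=F$, $\bar V=0$, reads
\[
(\p_t\pm\p_z)w_\pm=F_\pm,\qquad\p_tw_0=F_0,\qquad\bar w_+=\bar w_- .
\]
It is solved along characteristics, and $w$ vanishes for $z\ge t$ if $F$ does. The energy identity gives $\Lambda\|\p_t^iw_\pm\|\lesssim\|F\|_H$ for $i\le m$. By the equation, a mixed derivative of $w_\pm$ of order at most $m$ is a time derivative of the same order, plus derivatives of $F$ of order at most $m-1$. To the latter, and to $w_0$, we apply \eqref{poinc}. Thus $\Lambda\|w\|_H\lesssim\|F\|_H$, and Lemma \ref{lem:transfer} gives $[w]_{\Lambda H}\lesssim[F]_H$. Since $\pi_t+\gamma V_z=F_q+F_h$, Lemma \ref{lem:prod} yields
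\[
[\cK_0w]_H\lesssim\big((rK)^{-1}+T\big)[F]_H .
\]
We fix $r$ small, then $K$ large, then $T$ small, so that $\cK_0L_0^{-1}$ has norm at most $1/2$. A Neumann series solves the linearized problem at any $\underline W$ as in Lemma \ref{lem:red}.

(2) \underline{The nonlinear problem}. Take $\underline W=W^\circ-\se_VV^\circ((t-z)_+,x,0)$. Since $\bar V^\circ=O(t^{M+1})$, Lemma \ref{lem:red} applies and $\cN_0(\underline W)\in\cO^\wedge$. We look for $W^E=\underline W+Jw$, where $F=L_0w$ vanishes for $z\ge t$. The equation becomes
\[
F=\cK_0w-D\cN_0(\underline W)-\cQ_0(w).
\]
By \eqref{N}, $\cQ_0$ consists of a power series in $(w,\p_xw)$ starting at degree two, and of terms $fVw_z$ and $g(w)\pi_z$. Here $g$ is a power series with $g(0)=0$. To treat the $z$-derivatives we use
\[
(z\mp t)\p_zw_\pm=Sw_\pm-tF_\pm,\qquad V\p_zw_0=(\sA V_z)(Sw_0-tF_0).
\]
They put the last two kinds of terms in the form of Lemma \ref{lem:prod}(iv), with $[g_i]_H\lesssim[F]_H$. Hence, in a small ball,
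\[
[\cQ_0(w)-\cQ_0(w')]_H\lesssim([F]_H+[F']_H)[F-F']_H .
\]
The norm of $D\cN_0(\underline W)$ tends to zero with $T$, so the contraction principle gives $W^E$. Step (1) then applies with $\underline W=W^E$.
\end{proof}

\subsection{The boundary layer equations}

For $\xi=(U^b,h^b)(t,x,Y)$ put $W^b=(-h^b,U^b,0,h^b)$. For a scalar function $\cV(t,x,Y)$, let $\cP(\xi,\cV)$ denote the rows $q,U,h$ of
\[
W^b_t+\big(Y\overline{V^E_z}+\cV\big)W^b_Y+\se\cV_Y+\delta\cT-BW^b_{YY}-Q[\bw^b_Y],\qquad\delta\cT=\cT(\bar W^E+W^b)-\cT(\bar W^E).
\]
All coefficients are taken at $z=0$, and $B,Q$ are evaluated at $\bar W^E+W^b$. The boundary conditions at $Y=0$ are $\cV=0$, $U^b=u_w-\bar U^E$, and either $h^b_Y=0$ or $h^b=\log\theta_w-\bar h^E$. These boundary values are flat.

\begin{proposition}\label{prop:P}
The problem $\cP(\xi,\cV)=0$ has a solution, independent of $\e$, with $\xi,\cV_Y\in\cI$. For every $R\in\cI$, the linearized problem $\cP'(\xi,\cV)(\xi',\cV')=R$ with homogeneous boundary conditions has a solution with $\xi',\cV'_Y\in\cI$.
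\end{proposition}

\begin{proof}
The sum of the rows $q$ and $h$ is
\begin{equation}\label{VY}
\gamma\cV_Y=b_hh^b_{YY}+Q_h-\delta\cT_q-\delta\cT_h ,
\end{equation}
which determines $\cV$. After substitution, the rows $U$ and $h$ become
\[
\xi_t-\mathsf d\,\xi_{YY}=\mathcal G_1\xi+\mathcal G_2(\xi),\qquad\mathsf d(x)=\diag(b_U,b_h/\gamma)\big|_{t=z=0,\,W=W^\circ}.
\]
The linear part $\mathcal G_1\xi$ is a sum of terms $f\xi$, $f\p_x\xi$, $tf\xi_{YY}$ and
\[
fY\xi_Y=fS\xi-tf\xi_t,
\]
with $f=f(t,x)\in\cB$. The part $\mathcal G_2$ is the sum of $-\cV\xi_Y$ and a convergent power series in $(\xi,\p_x\xi,\xi_Y,\xi_{YY})$ starting at degree two.

For large $\Lambda$ and homogeneous boundary conditions, the solution of $\xi_t-\mathsf d\xi_{YY}=F$ satisfies
\[
\|(\xi_t,\xi_{YY})\|_I+\Lambda^{1/2}\|\xi_Y\|_I+\Lambda\|\xi\|_I\lesssim\|F\|_I .
\]
To see this, take the Laplace transform in $t$, test with $\langle Y\rangle^{2m}\xi$, and take real and imaginary parts. This bounds the time derivatives, and the $Y$-derivatives follow from the equation. By Lemma \ref{lem:transfer} the same bound holds for $[\,\cdot\,]_I$. Lemma \ref{lem:prod} and \eqref{VY} then give
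\[
[\mathcal G_1\xi]_I\lesssim\big((rK)^{-1}+T\big)[F]_I,
\]
and show that $\mathcal G_2$ is analytic and at least quadratic in $F$ near $0$.

We lift the Dirichlet data by multiplying them by $e^{-Y}$. The norms of this lift tend to zero with $T$. Choosing $r$, $K$ and $T$ in this order, we obtain $\xi$ by contraction, and its norms also tend to zero with $T$.

In the linearized problem, $R_q+R_h$ is added to the linearization of \eqref{VY}. The resulting equation for $\xi'$ has a source in $\cI$ and the operator $\p_t-\mathsf d\p_Y^2-\mathcal G_1-\mathcal G_2'(\xi)$. By the same estimates, with an index $m$ and a radius $r$ adapted to $R$, this operator is invertible by a Neumann series.
\end{proof}

\subsection{Higher order corrections}

\begin{proposition}\label{prop:app}
Given $N$, if $M$ is large enough, there is $W^a$ satisfying the initial and boundary conditions exactly, with
\[
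W^a-W^E-W^b\in\e(\cB+\cI),\qquad\cN_\e(W^a)\in\e^N(\cO+\cI).
\]
\end{proposition}

\begin{proof}
(1) \underline{The initial time}. Consider the Taylor polynomial of degree $M$ in $t$ of $(q,\bu,h)$ computed from \eqref{NSF}, minus its value for $\e=0$. In the new variables this difference is $\e^2W'$ with $W'\in\cA$. By (H2), $W'$ satisfies the homogeneous boundary conditions. In a complex domain,
\[
\cN_\e(W^\circ+\e^2W')=O\big(\e^2|t|^M(1+|z|)^{-1}\big).
\]
Put $W^c=W^E+\e^2W'$. The difference $\cN_\e(W^c)-\cN_\e(W^\circ+\e^2W')$ lies in $\cO$, is analytic in $\e^2$, and vanishes for $\e=0$. Hence $\cN_\e(W^c)\in\e^2\cO$.

(2) \underline{Admissible corrections}. Let $\cC$ be the class of $w\in\cO+\cI$ such that $V,\pi\in\cO+\e\cI$ and $\bar V=0$. For $w\in\cC$ we have $V_z,\pi_z\in\cO+\cI$ and $V/z\in\cM$. Writing $V\p_z=(V/z)\,z\p_z$ on $\cI$, we see that $Vw'_z\in\cO+\cI$ for $w,w'\in\cC$. The same holds if one of $w,w'$ is replaced by $W^c$. Now $\cN_\e$ is analytic in $W$ and polynomial in
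\[
W_t,\quad\p_xW,\quad\p_x^2W,\quad\e W_z,\quad\e\p_xW_z,\quad\e^2W_{zz},\quad V_z,\quad\pi_z,\quad VW_z .
\]
Therefore, if $W^1\in W^c+\cC$, $W\in W^1+\e\cC$, $w\in\cC$ and $k\ge1$, then
\begin{equation}\label{taylor}
\cN_\e(W+\e^kw)\in\cN_\e(W)+\e^k\cN_\e'(W^1)w+\e^{k+1}(\cO+\cI).
\end{equation}

If $\cV_Y\in\cI$ and $\cV|_{Y=0}=0$, let $\cV_\infty$ be the limit of $\cV$ as $Y\to\infty$, and put
\[
\cV^\natural=(\cV-\cV_\infty)+\cV_\infty e^{-z}\in\cI+\cO .
\]
Then $\cV^\natural=0$ at $z=0$, $\p_z(\e\cV^\natural)\in\cV_Y+\e\cO$, and $(\cV^\natural-\cV)\cI\subset\e\cI$.

(3) \underline{The leading order}. Take $(\xi,\cV)$ from Proposition \ref{prop:P} and consider $W^c+W^b+\e\se_V\cV^\natural$. In the insulated case, add $\e\overline{h^E_z}e^{-Y}(-1,0,0,1)$. All boundary conditions then hold.

Insert this function into \eqref{N}. In products with elements of $\cI$, replace each function of $\cB$ by its trace, and $V^c/\e$ by $Y\overline{V^E_z}$. The errors lie in $\e\cI$. Modulo $\e(\cO+\cI)$, the rows $q,U,h$ equal $\cP(\xi,\cV)=0$. Since $W^b$ has no $\pi$ or $V$ component, the row $V$ equals some $R_V\in\cI$. Adding
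\begin{equation}\label{press}
\e P\ \text{ to }q,\qquad P=\int_Y^\infty\frac{R_V}a\,dY\in\cI,
\end{equation}
adds $aP_Y=-R_V$ to the row $V$, and otherwise only terms in $\e(\cO+\cI)$. We obtain $W^1\in W^c+\cC$ with $\cN_\e(W^1)\in\e(\cO+\cI)$.

(4) \underline{Induction}. Suppose that $W^k\in W^1+\e\cC$ satisfies the boundary conditions and $\cN_\e(W^k)\in\e^k(\cO+\cI)$. We add three corrections of the form $\e^kw$, with $w\in\cC$ satisfying the homogeneous boundary conditions, and use \eqref{taylor}.

First, let $w^o\in\cO$ with $\bar V^o=0$. Put $w=w^o+e^{-Y}(\lambda,-\bar U^o,0,-\lambda)$, where $\lambda=\bar h^o$ for prescribed temperature and $\lambda=-\e\overline{h^o_z}$ for the insulated wall. Then
\[
\cN_\e'(W^1)w\in\cN_0'(W^E)w^o+\e\cO+\cI .
\]
By Proposition \ref{prop:E} we can thus reduce the residual to $\e^k\cI+\e^{k+1}\cO$.

Second, let $\xi'=(U',h')$ and $w=(-h',U',\e\cV'^\natural,h')$. The replacements made in step (3) give
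\[
\cN_\e'(W^1)w\in\cP'(\xi,\cV)(\xi',\cV')+\se_V\cI+\e(\cO+\cI).
\]
By Proposition \ref{prop:P} we can reduce the residual to $\e^k\se_V\cI+\e^{k+1}(\cO+\cI)$.

Third, we remove the term in $\e^k\se_V\cI$ by a correction $w=(\e P,0,0,0)$ as in \eqref{press}. This gives $W^{k+1}$. Finally we put $W^a=W^N$.
\end{proof}

\section{A priori estimates}

In this section we correct $W^a$ so that its residual becomes exponentially small.

\begin{proposition}\label{prop:exp}
Let $N$ be a sufficiently large absolute constant. There are $T,c>0$ such that, for small $\e$, there is a function $\widetilde W$ on $[0,T]$ that satisfies the initial and boundary conditions and has the following properties. With $\nabla=(\p_x,\p_z)$ and $R=\cN_\e(\widetilde W)$,
\[
\|(1,\nu\p_t,\nu\nabla,\nu^2\nabla^2)(\widetilde W-W^a)\|_{L^\infty}\le\e,\qquad\|(R,\nabla R_q)\|_{L^2\cap L^\infty}\le e^{-c/\nu}.
\]
\end{proposition}

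\subsection{Estimate on the one-dimensional system}

Let $b^0(x,z)$ be the value of $B(W^\circ)$ at $t=0$, and put
\[
L_\nu w=L_0w-\nu\p_z(b^0\p_zw).
\]
We impose zero initial data and the conditions $U=V=0$, and $h_z=0$ or $h=0$, at $z=0$.

Let $\mathbb V$ be the space of test functions $\varphi=(\varphi_q,\boldsymbol\varphi)\in L^2(\R_+)\times H^1(\R_+)$ that satisfy the Dirichlet conditions among these. Give it the norm $\|\varphi\|_{L^2}+\Lambda^{-1/2}\e\|\boldsymbol\varphi_z\|_{L^2}$. Define
\begin{align*}
\|F\|_*&=\|e^{-\Lambda t}F\|_{L^2(0,T;\mathbb V')}\le\|F\|,&\|F\|_{\cY}&=\|F\|_*+\nu\|(F,\nu\p_zF_q)\|_{\cH},\\
\|w\|_X&=\|(\nu^{-1}w,\,w_t,\,w_z,\,\nu\bw_{zz},\,\nu q_{tz})\|_{\cH},&\|w\|_{\cX}&=\Lambda\|w\|+\Lambda^{1/2}\|\e\bw_z\|+\nu\|w\|_X .
\end{align*}

\begin{lemma}\label{lem:1d}
For all $x$ and $\Lambda\ge1$, the equation $L_\nu w=F$ has a unique solution, and $\|w\|_{\cX}\lesssim\|F\|_{\cY}$.
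\end{lemma}

The proof is in Appendix \ref{app}. For diagonal $f\in\cM$ with zero $q$ entry we have
\begin{equation}\label{second}
\|\nu\p_z(f\p_zw)\|_{\cY}\lesssim\|w\|_{\cX}.
\end{equation}
For the norm $\|\cdot\|_*$ this follows by integration by parts; in each row either the test function or $h_z$ vanishes at $z=0$. Hence Lemma \ref{lem:transfer} gives $[w]_{\cX}\lesssim[L_\nu w]_{\cY}$ for small $r$.

By \eqref{poinc} and $\|g_z\|^2\lesssim\|g\|\,\|g_{zz}\|$, the norm $\|w\|_X$ controls $\Lambda\|(w,\nu q_z)\|_{\cH}$ and $\Lambda^{1/2}\|\e\bw_z\|_{\cH}$. With $\|g\|_\circ=\|g\|+\nu\|g\|_{\cH}$ we conclude that
\begin{equation}\label{gain}
[w]_{\Lambda\circ}+[\e\bw_z]_{\Lambda^{1/2}\circ}+\nu[\nu q_z]_{\Lambda\cH}+[w]_{\cX}\lesssim[L_\nu w]_{\cY}.
\end{equation}

\subsection{Estimate on the linearized operator}

From now on $\omega=1-tV^a/z$ and $Jw=(q,U,\omega V,h)$.

\begin{lemma}\label{lem:red2}
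There is a diagonal matrix $D$ with $D^{\pm1}\in\cM$ such that
\[
D\cN_\e'(W^a)Jw=L_\nu w-\cK w .
\]
Each row of $\cK w$ is a linear combination, with coefficients in $\cM$, of the following terms:
\begin{enumerate}[label=\textup{(\alph*)}]
\item in every row: $w$, $\p_xw$, $Sq$ and $tV/z$;
\item in the rows $U,V,h$: $Sw$, $\e\bw_z$, $\nu\p_x\bw_z$, $\nu\p_x^2\bw$, and $t\nu\p_z^2$ applied to the unknown of that row;
\item in the row $V$: $\e q_z$ and $t(\pi_t+\gamma V_z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:app}, $\p_z(W^a-W^b)\in\cM$. In particular $V^a_z$, $\pi^a_z$ and $V^a/z$ belong to $\cM$, and so does $\omega^{\pm1}$. Moreover,
\[
W^b_z=\frac tz\cdot\frac{YW^b_Y}t\in\frac tz\cM,\qquad\omega_z=-\frac tz\Big(V^a_z-\frac{V^a}z\Big)\in\frac tz\cM .
\]
So the singular terms $VW^a_z$ and $\omega_zV$ are of type (a). In the linearization of the viscous terms, each $z$-derivative that falls on $W^a$ or $\omega$ uses up one factor $\e$. These terms are therefore of types (a) and (b), except for the principal part $\nu B(W^a)J\p_z^2w$.

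Apply \eqref{id1} with $V^a$ in place of $\underline V$. Divide the rows $q,U,h$ by $\omega$, and the row $V$ by $\omega^2$. Modulo the listed terms, the inviscid part of the rows $q,U,h$ is that of $L_0w$. The inviscid part of the row $V$ is $V_t+a(W^a)\omega^{-2}\pi_z$.

Let $\omega^E$, $\Gamma$ and $\beta$ be the functions of Lemma \ref{lem:red} for $\underline W=W^E$. Multiply the row $V$ by
\[
e^{-h^b}(\omega/\omega^E)^2=1+t\ell .
\]
Since $h^b\in t\cI$, $\omega-\omega^E=-t(V^a-V^E)/z$ and $V^a-V^E\in\e\cM$, we have $\ell\in\cM$ and $z\ell\in\e\cM$. Also $a(W^a)\in a(W^E)e^{h^b}+\e\cM$. The inviscid part of the row becomes
\[
V_t+\frac\Gamma\gamma\pi_z+t\ell V_t+\e f\pi_z,\qquad f\in\cM .
\]
The last term is of types (b) and (c). The term $t\ell V_t=\ell SV-(z\ell)V_z$ is of type (b). Now apply \eqref{id2} and divide the row by $1+t^2\beta$.

All factors used equal $1$ at $t=0$. Hence the coefficient of $-\nu\p_z^2w$ is diagonal, lies in $b^0+t\cM$, and has zero $q$ entry. The difference between this term and $-\nu\p_z(b^0\p_zw)$ is of type (b).
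\end{proof}

Let $\Pi=\chi(\nu D_x)$, where $\chi\in C_c^\infty(\R^{d-1})$ is real, even and equal to $1$ on the unit ball. The operators $\Pi$ and $\nu\Pi\p_x$ are convolutions in $x$ with kernels bounded in $L^1$. They commute with $Z$, so they are bounded in all our norms. In addition,
\begin{equation}\label{half}
[\e\Pi\p_xg]_G\lesssim(rK)^{-1/2}[g]_{\Lambda^{1/2}G}.
\end{equation}
Indeed, let $A_1$ and $A_2$ be the suprema over $x$ of $\|Z^\alpha g\|_G$ and $\|Z^\alpha\p_xg\|_G$. Then, for any $\sigma>0$,
\[
\|\e\Pi\p_xZ^\alpha g\|_G\lesssim\min(\e^{-1}A_1,\e A_2)\le\sigma A_1+\sigma^{-1}A_2 .
\]
Choose $\sigma=(\Lambda_\alpha/rK)^{1/2}$, sum over $\alpha$, and use Lemma \ref{lem:prod}(i).

A superscript $\Pi$ on an expression in $w$ will mean that every $\p_x$ acting on $w$ is replaced by $\Pi\p_x$.

\begin{lemma}\label{lem:K}
For small $r$, we have $[\cK^\Pi w]_{\cY}\lesssim\big((rK)^{-1/2}+T+\e\big)[L_\nu w]_{\cY}$.
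\end{lemma}

\begin{proof}
Let $F=L_\nu w$ and $[F]_{\cY}=1$. By Lemma \ref{lem:prod}(ii) we may ignore the coefficients. A term $g$ in the rows $U,V,h$ has $\cY$-norm at most $\|g\|_\circ$. In the row $q$ we must add $\nu\|\nu g_z\|_{\cH}$.

(1) \underline{Terms controlled by the decrease of the radius}. By \eqref{gain} and Lemma \ref{lem:prod}(i), the terms $w$, $Sw$, $\Pi\p_xw$ and $\nu(\Pi\p_x)^2\bw$ are $O((rK)^{-1})$ in $[\,\cdot\,]_\circ$. By \eqref{gain} and \eqref{half}, the terms $\e\bw_z$ and $\nu\Pi\p_x\bw_z$ are $O((rK)^{-1/2})$.

In the row $q$, the additional quantities are $\nu[\,\cdot\,]_{\cH}$ of $\nu q_z$, $Z(\nu q_z)$, $\nu\bw_z$ and $\nu\Pi\p_x\bw_z$. The first two are $O((rK)^{-1})$ by the third term in \eqref{gain}. The last two have just been estimated.

(2) \underline{The term $tV/z$}. We have $V_z=F_q-q_t$, $tq_t=Sq-zq_z$ and $\sA(zq_z)=q-\sA q$. Hence
\[
\frac{tV}z=\sA\big(tF_q-Sq-q\big)+q .
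\]
Since $\|F_q\|\le\|F\|_*$, Hardy's inequality gives $[tV/z]_{L^2}\lesssim T+(rK)^{-1}$. For the rest of the norm we use $V/z=\sA V_z$:
\[
\nu\big[\big(tV/z,\ \nu\p_z(tV/z)\big)\big]_{\cH}\lesssim T\nu[(V_z,\nu V_{zz})]_{\cH}\lesssim T .
\]

(3) \underline{Terms of second order}. The terms $t\nu\p_z^2$ are $O(T)$ by \eqref{second}. Next,
\[
\pi_t+\gamma V_z=F_q+F_h+\nu\p_z(b^0_hh_z).
\]
A test function for the row $V$ vanishes at $z=0$, so it is also admissible for the rows $q$ and $h$. Thus this expression, placed in the row $V$, has bounded norm. The factor $t$ makes it $O(T)$.

(4) \underline{The term $\e q_z$}. In the row $V$, integration by parts gives $\|\e q_z\|_*\le\Lambda^{1/2}\|q\|$, which contributes $O(K^{-1/2})$. Finally $\nu[\e q_z]_{\cH}\le\e\nu[w]_X\lesssim\e$.
\end{proof}

We now fix $r$, then $K$, then $T$, so that $\cK^\Pi L_\nu^{-1}$ has norm at most $1/2$ for small $\e$. From here on constants may depend on $r,K,T$.

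\subsection{Estimate on the nonlinear terms}

Define $\cQ$ by
\[
D\cN_\e(W^a+Jw)=D\cN_\e(W^a)+L_\nu w-\cK w+\cQ(w).
\]

\begin{lemma}\label{lem:Q}
There is an absolute constant $N_0$ such that, if $[w]_{\cX},[w']_{\cX}\le\e^{N_0}$ and $\e$ is small, then
\[
[\cQ^\Pi(w)-\cQ^\Pi(w')]_{\cY}\le C\e^{-N_0}([w]_{\cX}+[w']_{\cX})[w-w']_{\cX}.
\]
\end{lemma}

\begin{proof}
By \eqref{N}, $\cQ^\Pi(w)$ is a power series in $w$ and a polynomial of degree at most two in
\[
\Pi\p_xw,\quad w_z,\quad\bw_{zz},\quad\Pi\p_x\bw_z,\quad(\Pi\p_x)^2\bw .
\]
It starts at total degree two, and its coefficients lie in $\nu^{-1}\cM$. Each of the listed factors, and $w$ itself, has $[\,\cdot\,]_{\cH}$-norm at most $C\nu^{-2}[w]_{\cX}$.

In the row $q$ we need one more $z$-derivative. This row contains only $w$, $\Pi\p_xw$ and
\[
Vq_z=(\sA V_z)(Sq-tq_t).
\]
The $z$-derivatives of $w$, $\Pi\p_xw$, $\sA V_z$, $Sq$ and $q_t$ obey the same bound, as do these functions themselves. For $Sq$ this follows from \eqref{poinc} and Lemma \ref{lem:prod}(i), and for the others from the definition of $X$. Lemma \ref{lem:prod}(iii) completes the proof.
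\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
By Proposition \ref{prop:app}, $[D\cN_\e(W^a)]_{\cY}\le C\e^N$, if $r$ was chosen small enough. Let $N>N_0$. By Lemmas \ref{lem:K} and \ref{lem:Q}, the map
\[
F\mapsto\cK^\Pi w-\cQ^\Pi(w)-D\cN_\e(W^a),\qquad w=L_\nu^{-1}F,
\]
is a contraction on a ball of radius $C\e^N$ for small $\e$. Its fixed point satisfies $[w]_{\cX}\le C\e^N$. Put $\widetilde W=W^a+Jw$.

We have $\|g\|_{L^\infty_{t,z}}+\|g\|_{L^2_{t,z}}\le C\nu^{-1}\|g\|_{\cH}$ for $\Lambda\le 3K$. This bounds $w$, $w_t$, $w_z$, $\bw_{zz}$ and their first two $x$-derivatives by $\e^N$ times a fixed power of $\e^{-1}$. The same holds for $q_{zz}$, because $q_z$ and $q_{tz}$ lie in $L^2_tH^2_z$. The first assertion follows for large $N$.

Since $KT\le1$, we also have $\sup_x\|\p_x^\alpha w\|_{X,\Lambda=K}\le\nu^{-1}(e/r)^{|\alpha|}\alpha!$. Hence the Fourier coefficients of $w$ in $x$ satisfy $\|\hat w(k)\|_X\le C\nu^{-1}e^{-2c|k|}$ for some $c>0$. Consequently $(1-\Pi)w$ and any fixed number of its $x$-derivatives are $O(e^{-3c/(2\nu)})$ in $L^\infty_xX$. Finally,
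\[
DR=(\cK^\Pi-\cK)w+\cQ(w)-\cQ^\Pi(w).
\]
Every term on the right contains a derivative of $(1-\Pi)w$ as a factor, and the other factors are bounded by powers of $\e^{-1}$. In the row $q$ the terms involve only $w$ and $\p_xw$, so we may differentiate once more. This gives the second assertion.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $N$ as in Proposition \ref{prop:exp}, and then $M$ as in Proposition \ref{prop:app}.

(1) \underline{The rescaled problem}. Return to the unknowns $(q,\bu,h)$ and the variables $(t,x,y)$, and divide these variables by $\nu$. The equations become those with $\e=1$, for $t<T/\nu$, on a torus of size $1/\nu$. The function $\widetilde W=(\tilde q,\tilde\bu,\tilde h)$, its time derivative, and its space derivatives up to order two are bounded uniformly in $\e$. Let $n=d+3$. After decreasing $c$, the residual satisfies $\|(R,\nabla R_q)\|_{L^n}\le e^{-c/\nu}$.

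We look for the solution in the form $\widetilde W+(\varrho,\zeta)$, where $\zeta=(\zeta_\bu,\zeta_h)$ and $\varrho$ have zero initial data and $\zeta$ satisfies the homogeneous boundary conditions. The equations are
\begin{align}
\varrho_t+(\tilde\bu+\zeta_\bu)\cdot\nabla\varrho&=-\dv\zeta_\bu-\zeta_\bu\cdot\nabla\tilde q-R_q,\label{tr}\\
\zeta_t-\mathbb A\zeta&=G(\varrho,\zeta).\label{par}
\end{align}
Here
\[
\mathbb A\zeta=e^{-\tilde q}\big(\mu\Delta\zeta_\bu+(\mu+\mu')\nabla\dv\zeta_\bu,\ (\gamma-1)\kappa\Delta\zeta_h\big),
\]
with coefficients evaluated at $\widetilde W$. As long as $\varrho,\zeta,\nabla\zeta$ are small in $L^\infty$,
\begin{equation}\label{G}
|G|\le C\big(|\varrho|+|\nabla\varrho|+|\zeta|+|\nabla\zeta|+|R|\big)+C(|\varrho|+|\zeta|)|\nabla^2\zeta| .
\end{equation}

Write $\|g\|_n=\|e^{-\Lambda t}g\|_{L^n_{t,x,y}}$. We use maximal $L^n$ regularity \cite{So,DHP} in the following form. The operator $\mathbb A$ is a strongly elliptic system with Dirichlet conditions, together with a scalar operator with a Dirichlet or Neumann condition. Its coefficients are bounded and uniformly Lipschitz. Then $\zeta_t-\mathbb A\zeta=G$, with zero initial and boundary data, has a unique solution, and for $\Lambda\ge\Lambda_0$
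\begin{equation}\label{MR}
|||\zeta|||:=\Lambda\|\zeta\|_n+\Lambda^{1/2}\|\nabla\zeta\|_n+\|(\zeta_t,\nabla^2\zeta)\|_n\le C\|G\|_n .
\end{equation}
The estimate is obtained by freezing coefficients on small cubes. So $C$ and $\Lambda_0$ depend only on the ellipticity and the bounds of the coefficients, and not on the period or the length of the time interval.

(2) \underline{Existence}. Let $\delta=e^{-c/(2\nu)}$. We work on $t\le T_1/\nu$, with $T_1=\min(T,c/(4\Lambda))$, and consider the ball $|||\zeta|||\le\delta$. Since $n>d+2$,
\[
\|(\zeta,\nabla\zeta)\|_{L^\infty}\le Ce^{\Lambda T_1/\nu}\delta\le C\delta^{1/2}.
\]
The velocity in \eqref{tr} is therefore uniformly Lipschitz, and it is tangent to the wall. For large $\Lambda$, the solution of \eqref{tr} satisfies
\[
\Lambda\|(\varrho,\nabla\varrho)\|_n+\sup_te^{-\Lambda t}\|\varrho(t)\|_{W^{1,n}}\le C\delta .
\]
In particular $\|\varrho\|_{L^\infty}\le C\delta^{1/2}$. By \eqref{G} and \eqref{MR}, the solution $\zeta^{\rm new}$ of \eqref{par} with the source $G(\varrho,\zeta)$ satisfies
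\[
|||\zeta^{\rm new}|||\le C(\Lambda^{-1/2}+\delta^{1/2})\delta .
\]
We fix $\Lambda$ large, independently of $\e$. For small $\e$ the map $\zeta\mapsto\zeta^{\rm new}$ then preserves the ball.

The ball is convex, and it is compact and metrizable in the weak topology. If $\zeta_j\rightharpoonup\zeta$ in the ball, then $\zeta_j$, $\nabla\zeta_j$ and $\varrho_j$ converge locally uniformly, and $\nabla\varrho_j$ converges weakly. As $G$ is affine in $(\nabla\varrho,\nabla^2\zeta)$, the map is weakly continuous. The Schauder--Tychonoff theorem gives a fixed point.

Undoing the scaling, we obtain a strong solution of \eqref{NSF} on $[0,T_1]$, at distance $O(e^{-c/(4\nu)})$ from $\widetilde W$ in $L^\infty$. We rename $T_1$ as $T$. By Propositions \ref{prop:app} and \ref{prop:exp},
\begin{equation}\label{final}
\|W^\e-W^E-W^b\|_{L^\infty}\le C\e .
\end{equation}

(3) \underline{Identification of the layer}. Recall that $\Phi=\phi_1z+O(z^2)$. With $\eta=\phi_1Y$, define
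\begin{gather*}
\rho^P=e^{\bar q^E-h^b},\qquad u^P=\bar U^E+U^b,\qquad\theta^P=e^{\bar h^E+h^b},\\
v^P=\phi_1\big(Y\overline{V^E_z}+\cV\big)+Y(\p_t+u^P\cdot\nabla_x)\phi_1 .
\end{gather*}
Consider the functions $(\rho,u,v/\e,\theta)$ associated with $W^a$, evaluated at $y=\e\eta$. As $\e\to0$ they converge to $(\rho^P,u^P,v^P,\theta^P)$ in $C^2_{\rm loc}$ in the variables $(t,x,\eta)$. This follows from the form $W^a\in W^1+\e\cC$ obtained in the proof of Proposition \ref{prop:app}. Since $\cN_\e(W^a)=O(\e)$, we may pass to the limit in the continuity, tangential momentum and temperature equations. This gives \eqref{BL}; the initial, boundary and matching conditions hold by construction.

It remains to express \eqref{final} in the original variables. As $Y^2W^b_Y$ is bounded and $y$ is comparable to $z$, replacing $z/\e$ by $y/(\e\phi_1)$ in $W^b$ costs $O(\e)$. The affine map $(U,V)\mapsto\bu$ sends the increment $(U^b,0)$ to $(U^b,0)+O(z|U^b|)$, and $zW^b=O(\e)$. For the same reason, $\theta^E(e^{h^b}-1)=\bar\theta^E(e^{h^b}-1)+O(\e)$, and likewise for $\rho$. Finally, $W^b$ has no $\pi$ component. Thus \eqref{final} implies \eqref{main}. The profiles are square integrable in $\eta$, which gives the rate $\e^{1/2}$ in $L^2_{\rm loc}$.
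\end{proof}

\begin{appendices}
\section{Proof of Lemma \ref{lem:1d}}\label{app}

Extend $F$ by even reflection about $t=T$, and by zero for $t>2T$. This at most doubles its norm, because the weight $e^{-\Lambda t}$ is decreasing. We take the Laplace transform in $t$, with variable $\tau$ and $\mathrm{Re}\,\tau=\Lambda$. In this appendix $\|\cdot\|$ is the norm of $L^2(\R_+)$, and we write $b$ for $b^0$. The equations are
\begin{equation}\label{res}
\begin{aligned}
&\tau q+V_z=F_q,&&\tau U-\nu(b_UU_z)_z=F_U,\\
&\tau V+\gamma^{-1}(q+h)_z-\nu(b_VV_z)_z=F_V,\qquad&&\tau h+(\gamma-1)V_z-\nu(b_hh_z)_z=F_h .
\end{aligned}
\end{equation}

(1) \underline{Energy estimate}. Test \eqref{res} with $(q,U,\gamma V,h/(\gamma-1))$ and take real parts. The terms of first order cancel, since $V=0$ at $z=0$. We get
\[
\Lambda\|w\|^2+\nu\|\bw_z\|^2\lesssim\|F\|_{\mathbb V'}\big(\|w\|+\Lambda^{-1/2}\e\|\bw_z\|\big),
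\]
and hence
\begin{equation}\label{A1}
\Lambda\|w\|+\Lambda^{1/2}\e\|\bw_z\|\lesssim\|F\|_{\mathbb V'} .
\end{equation}
Eliminating $q=(F_q-V_z)/\tau$ leaves a coercive elliptic problem for $\bw$, because $\mathrm{Re}\,\tau^{-1}>0$. The Lax--Milgram lemma gives a solution, holomorphic in $\tau$, and elliptic regularity justifies the computations below.

(2) \underline{Higher derivatives}. Replace $(z,\tau,F)$ by $(z/\nu,\nu\tau,\nu F)$. Then \eqref{res} holds with $\nu=1$ and $\mathrm{Re}\,\tau>0$, and the derivatives of $b$ remain bounded. Put
\[
\langle\tau\rangle=1+|\tau|,\qquad|g|_k=\sum_{j\le k}\langle\tau\rangle^{(k-j)/2}\|\p_z^jg\|,\qquad\mathcal F=|F|_2+|\p_zF_q|_2 .
\]
For a scalar Dirichlet or Neumann problem, the standard resolvent estimate is $|g|_2\lesssim\|(\tau+1)g-(bg_z)_z\|$. Multiplying it by $\langle\tau\rangle$ and differentiating the equation twice, we get $|g|_4\lesssim|(\tau+1)g-(bg_z)_z|_2$. Applied to $U,V,h$, this yields
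\[
|\bw|_4\lesssim\mathcal F+|\bw|_3+|q_z|_2 .
\]
Next, differentiate the equation of $q$ and eliminate $V_{zz}$ with the equation of $V$:
\[
(b_V\tau+\gamma^{-1})q_z=b_V\p_zF_q+F_V-\tau V+(\p_zb_V)V_z-\gamma^{-1}h_z .
\]
The function $(b_V\tau+\gamma^{-1})^{-1}$ and its $z$-derivatives are $O(\langle\tau\rangle^{-1})$. Therefore
\[
|q_z|_2\lesssim\mathcal F+|\bw|_3,\qquad\langle\tau\rangle|q_z|_2\lesssim\mathcal F+|\bw|_4 .
\]
The equation of $q$ also gives $\langle\tau\rangle|q|_2\lesssim\mathcal F+|\bw|_3+|q|_2$. Thus $\mathcal E=|\bw|_4+\langle\tau\rangle(|q|_2+|q_z|_2)$ satisfies
\[
\mathcal E\lesssim\mathcal F+|\bw|_3+|q|_2 .
\]
Since $|q|_3\lesssim\mathcal E$, interpolation gives $|\bw|_3+|q|_2\le\delta\mathcal E+C_\delta\|w\|$ for every $\delta>0$. Hence
\begin{equation}\label{A2}
\mathcal E\lesssim\mathcal F+\|w\| .
\end{equation}

(3) \underline{Conclusion}. By the Paley--Wiener and Plancherel theorems, the inverse Laplace transform of $w$ vanishes for $t<0$ and solves $L_\nu w=F$. In the original variables, \eqref{A2} bounds $\nu\|w\|_X$ by $\nu\|(F,\nu\p_zF_q)\|_{\cH}$ plus the weighted $L^2$ norm of $w$. Since $\Lambda\ge1$, the latter is controlled by \eqref{A1}. Together these estimates give $\|w\|_{\cX}\lesssim\|F\|_{\cY}$. Uniqueness on $(0,T)$ follows from the energy identity. \qed
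\end{appendices}

\end{document}
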